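\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\YY}{\mathcal Y}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\II}{I\!I}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\im}{\operatorname{Im}}

\title{Boundaries of motivic cycles on Abelian and $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct motivic cycles from weakly holomorphic modular forms on the generic $K3$ surface over any orthogonal Shimura variety of dimension at most $12$, at any level, and on the powers of this surface. When the Shimura variety has dimension at least $3$ and has one dimensional cusps, we show that no other special divisors are residues of motivic cycles. For the generic Abelian surface with level $2$ structure we compute the whole group of indecomposable cycles in $H^3_{\M}(A,\Q(2))$.
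\end{abstract}

\tableofcontents

\section{Introduction}

We study two questions about the generic member of a modular family of surfaces. One asks which divisors on the base are boundaries of motivic cycles. The other asks for the whole group of such cycles. We treat the first for $K3$ surfaces of Picard number at least $8$, which include Kummer surfaces, and the second for Abelian surfaces with level $2$ structure. In both cases the answer is a space of weakly holomorphic modular forms.

\subsection{Motivic cycles.}

Let $A_\eta$ be the generic Abelian surface over the Siegel modular threefold of level $2$. For the discriminants $\Delta$ in a theorem of Birkenhake and Wilhelm, Sreekantan \cite{Sr1} constructs indecomposable cycles in $H^3_{\M}(A_\eta,\Q(2))$ which degenerate along a component of the Humbert surface $H_\Delta$. He expects the construction to extend to other $K3$ surfaces, and conjectures that over modular curves such cycles should come from weakly holomorphic modular forms.

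Let $V$ be a rational quadratic space of signature $(n,2)$ and $S$ a connected Shimura variety for $V$, of any level. Let $X_\eta$ be the generic $K3$ or Abelian surface with transcendental cohomology $V$. In the $K3$ case its Picard number is $20-n$. A vector $x\in V$ of positive norm defines a Noether--Lefschetz divisor, along which $x$ is a new divisor class on the fibres. A \emph{special divisor of weight $j$} is a combination of such divisors, each carrying the traceless part of $x^j$. These tensors lie in a local system $V_j$. The \emph{residue} of a motivic cycle on $X_\eta^j$ is the $V_j$-part of the class of its boundary. Precise definitions are in Section \ref{prelim}.

\begin{thm}\label{main}
Let $1\le n\le 12$ and $j\ge1$, and let $D$ be a special divisor of weight $j$ with rational coefficients. Consider the following conditions.
\begin{enumerate}[(i)]
\item $D$ is the residue of a cycle in $H^{2j+1}_{\M}(X_\eta^j,\Q(j+1))$.
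\item The class of $D$ in $H^2(S,V_j)$ is zero.
\item $D$ is the divisor $Z(f)$ given by the principal part of a weakly holomorphic form $f$ of weight $1-\frac n2-j$, for the dual Weil representation of some lattice in $V$.
\end{enumerate}
Then (iii) $\Rightarrow$ (i) $\Rightarrow$ (ii). If $n\ge3$ and $V$ contains an isotropic plane, the three conditions are equivalent.
\end{thm}

An isotropic plane exists for the Siegel threefold and whenever $n\ge5$. When $j=1$ the residue is the boundary itself, up to boundaries of decomposable cycles, and a cycle with non-zero residue is indecomposable. So in these cases the boundaries of indecomposable cycles are subject only to the finitely many linear conditions (ii), with no restriction on the discriminant or the level.

The cycles all come from one family, the $K3$ surfaces of bidegree $(2,3)$ in $\CP^1\times\CP^2$. We ask for a section of degree $d$ of the genus one fibration through $k$ given points. If $k\le 3d+3$ this condition is expressed by Euler classes, which gives a rational equivalence on the $k$-th power of the surface. The number of relations so obtained is exactly the number allowed by modular forms on $\Gamma^1(3)$. We then restrict to other families and remove the resulting theta functions. This uses all large $k$, even for $j=1$.

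\subsection{Abelian surfaces with level two structure.}

In the setting of \cite{Sr1} we determine the group itself. Here $A_\eta$ is the Jacobian of the generic genus two curve in Rosenhain form. With $q=e^{2\pi i\tau}$, define $c(\Delta)$ by
$$\sum c(\Delta)q^{\Delta/8}=\eta(\tau)^3\Big(\sum_{r\in\ZZ}q^{r^2/2}\Big)^4=q^{1/8}+8q^{5/8}+21q^{9/8}+8q^{13/8}-48q^{17/8}+\cdots$$

\begin{thm}\label{two}
Let $L=U(2)\oplus U(2)\oplus\langle4\rangle$.
\begin{enumerate}[(a)]
\item The residue map gives an isomorphism
$$H^3_{\M}(A_\eta,\Q(2))_{ind}\otimes\C\;\simeq\;M^!_{-3/2}(\bar\rho_L).$$
The residues form a subspace of codimension $5$ in the special divisors of weight $1$ and level $2$.
\item Let $H$ be a component of $H_\Delta$ with $\Delta>1$. If $\Delta$ is odd, there is an indecomposable cycle whose boundary over the locus of Jacobians is supported precisely on $H$. If $\Delta$ is even, $H$ occurs in no residue.
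\item If $\Delta$ is odd and squarefree, there is an indecomposable cycle whose boundary over the whole threefold is supported on $H$ if and only if $c(\Delta)=0$.
\end{enumerate}
\end{thm}

Thus the main theorem of \cite{Sr1} holds for every odd $\Delta>1$ over the locus of Jacobians, which is where the Kummer plane used in its proof is defined. As stated there it needs amending. For $\Delta=5$ a boundary on a single component is impossible over the whole threefold, and for even $\Delta$ one must pass to a cover.

\subsection{Earlier work.}

The analogue of (iii) $\Rightarrow$ (i) for $j=0$ is the theorem of Borcherds \cite{Bo}. Special divisors with coefficients, and their modularity in cohomology, are due to Funke and Millson \cite{FM}. Particular cycles with Noether--Lefschetz boundaries were found by Collino \cite{Co} and Sreekantan \cite{Sr0,Sr1,Sr2,Sr3}. Ma \cite{Ma} attaches meromorphic Siegel modular forms to such cycles. The closest result to ours is that of Du \cite{Du}. Using a recurrence for graphs of isogenies on Kummer surfaces, he shows that weakly holomorphic forms give rational equivalences among Heegner cycles over $X_0(N)$ in every weight. For those curves his theorem is sharper than Theorem \ref{main}.

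Our compactification of the space of sections is Givental's \cite{Gi}. Curve counts and mirror symmetry are tied to Noether--Lefschetz theory in \cite{KMPS}, and virtual classes give relations in Chow groups of moduli of $K3$ surfaces in \cite{MOP,PY}. The implication (ii) $\Rightarrow$ (iii) is a converse theorem of the kind proved by Bruinier and Funke \cite{Br,BF}. We prove it by reading the modular form off a Fourier--Jacobi coefficient, as one does for Borcherds products \cite{GN}.

\subsection{Outline of paper.}

Section \ref{prelim} has the definitions, and Section \ref{converse} proves (ii) $\Rightarrow$ (iii). In Section \ref{family} we construct cycles on the surfaces of bidegree $(2,3)$, and in Section \ref{general} we finish the proof of Theorem \ref{main}. Theorem \ref{two} is proved in Section \ref{leveltwo}. The last section says what remains open.

\section{Special divisors and motivic cohomology.}\label{prelim}

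Varieties are complex, Chow groups have rational coefficients, and Tate twists are omitted. We put $e(t)=e^{2\pi it}$. The hyperbolic plane is $U$, the dual of a lattice $L$ is $L'$, and $L(N)$ is $L$ with its form multiplied by $N$. The group $H^2$ of a surface carries the negative of the intersection form, but $\beta\cdot\beta'$ and $\beta^2$ denote the usual intersection numbers.

\subsection{Special divisors.}

Let $Q$ be the form on $V$, with $(x,x)=2Q(x)$. Let $\DD$ be a component of the space of lines $\C w\subset V_\C$ with $(w,w)=0>(w,\bar w)$. Let $V_j\subset \mathrm{Sym}^jV$ be the traceless tensors and $x^{[j]}$ the projection of $x^j$. For $Q(x)>0$ let $\DD_x=x^\perp\subset\DD$, and let $[x]$ be $\DD_x$ with the coefficient $x^{[j]}$. Thus $[tx]=t^j[x]$. If $\varphi$ is a linear combination of characteristic functions of cosets of lattices and $m>0$, put
$$Z(m,\varphi)=\sum_{Q(x)=m}\varphi(x)[x].$$
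The \emph{special divisors of weight $j$} are the elements of the span of these. For $n\ge2$, strong approximation shows that the sum of the $[x]$ over any orbit of a congruence subgroup is special.

For an even lattice $L$ and $\mu\in L'/L$ we write $Z(m,\mu)$. It is invariant under the group $\Gamma_L$ of isometries of $L$ which preserve $\DD$ and act trivially on $L'/L$.

For $e$ isotropic and $u\perp e$, the Eichler transformation is
$$E(e,u)x=x+(x,e)u-(x,u)e-Q(u)(x,e)e.$$
If $L=U^2\oplus W$, let $E\subset\Gamma_L$ be generated by those with $e\in U^2$ and $u\in L$. \emph{Eichler's criterion} \cite[Proposition 3.3]{GHS} says that $E$ is transitive on the primitive vectors of $L'$ with given norm and given class in $L'/L$.

\subsection{The localization sequence.}

Let $S=\Gamma\backslash\DD$ with $\Gamma$ a neat congruence subgroup. Then $V_j$ is a variation of Hodge structure of weight $0$ on $S$. A class $\omega\in H^1(S^\circ,V_j)$, with $S^\circ\subset S$ Zariski open, has a residue in $V_j$ along each divisor. Along $\DD_x$ the residue is fixed by the stabiliser of $x$, so for $n\ge2$ it is a multiple of $x^{[j]}$. We always read residues on $\DD$, and use equivariant cohomology for groups with torsion.

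By the Gysin sequence, $D$ is the residue of some $\omega$ if and only if its class in $H^2(S,V_j)$ is zero. We then call $D$ \emph{homologically trivial}. By averaging, this does not depend on $\Gamma$.

A \emph{model} is a smooth projective family of $K3$ surfaces $X\to S'$, with $S'$ dominating $S$, together with an isometry of variations of Hodge structure between $V$ and the orthogonal complement of the generic N\'eron--Severi group. We also allow Abelian surfaces, and then ask only for a similitude. Let $\eta$ be the generic point of $S'$. The Betti class of a cycle
$$\Xi\in H^{2j+1}_{\M}(X^j_\eta,\Q(j+1))=CH^{j+1}(X^j_\eta,1)$$
has a component $\omega(\Xi)\in H^1(\eta,V_j)$. Its residue along a divisor $Z\subset S'$ is the $V_j$-component of the class of the boundary of $\Xi$ in the localization sequence
$$CH^{j+1}(X^j_{S'\setminus Z},1)\stackrel{\partial}{\longrightarrow}CH^j(X^j_Z)\longrightarrow CH^{j+1}(X^j).$$
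For $j=1$ the decomposable cycles are the norms from finite extensions of products of divisors and constants. They have residue zero, and the quotient by them is $H^3_{\M}(X_\eta,\Q(2))_{ind}$.

We call $D$ \emph{motivic} if it is the residue of a class $\omega$ whose pullback to some model is of the form $\omega(\Xi)$. Motivic divisors form a $\Q$-vector space and are homologically trivial. The next lemma shows that being motivic is the same as condition (i).

\begin{lem}\label{models}
If $D$ is motivic, then $\Xi$ can be found on any given model.
\end{lem}

\begin{proof}
An isogeny of degree $r$ between Abelian surfaces multiplies the form by $r$, and passing to the Kummer surface multiplies it by $2$. So after a finite base change, an Abelian model is linked to a $K3$ model by algebraic correspondences inducing the identity of $V$.

Given two $K3$ models, pull them back to a common base. At a very general point the identity of $V$ extends, by Witt's theorem, to a rational Hodge isometry of $H^2$. Every such isometry between projective $K3$ surfaces is algebraic \cite{Bu}, and the correspondence spreads out over a finite cover. Its $j$-th power transports $\Xi$. Finally, restrict to a multisection over the base of the given model and take the trace.
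\end{proof}

\subsection{Weakly holomorphic modular forms.}

Put $\kappa=\frac n2+1+j$. Let $\rho_L$ be the Weil representation on $\C[L'/L]$, let $S_\kappa(\rho_L)$ be the space of cusp forms, and let $M^!_{2-\kappa}(\bar\rho_L)$ be the space of weakly holomorphic forms of the dual type. For $f$ in the latter, with coefficients $c_f$, put
$$Z(f)=\sum_{m>0,\ \mu}c_f(-m,\mu)Z(m,\mu).$$
A form for $L$ lifts to any sublattice without changing $Z(f)$. So the $Z(f)$, for all even lattices in $V$, form a vector space $\BB$. It is defined over $\Q$, because each $M^!_{2-\kappa}(\bar\rho_L)$ has a basis with rational coefficients \cite{Mc}.

We use Borcherds' duality \cite[Theorem 3.1]{Bo}. A formal series without constant term, with the exponents and parity of a form in $S_\kappa(\rho_L)$, is a cusp form if and only if it pairs to zero with all principal parts from $M^!_{2-\kappa}(\bar\rho_L)$. Dually, the principal parts are the polar parts of the right exponents and parity which pair to zero with all cusp forms.

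For a linear functional $\ell$ on special divisors put $\Theta_\ell(\varphi)=\sum_{m>0}\ell(Z(m,\varphi))q^m$. Let $\hat\varphi$ be the Fourier transform of $\varphi$. Call $\varphi$ \emph{good} for $\ell$ if $\Theta_\ell(\varphi)$ and $\Theta_\ell(\hat\varphi)$ converge on the upper half plane and
$$\Theta_\ell(\varphi)(-1/\tau)=e\big(\tfrac{2-n}8\big)\,\tau^\kappa\,\Theta_\ell(\hat\varphi)(\tau).$$
The vector $(\Theta_\ell(\mu))_{\mu\in L'/L}$ lies in $S_\kappa(\rho_L)$ if and only if all the cosets $\mu$ are good. Hence
\begin{equation}\label{good}
\ell(\BB)=0\iff\text{every $\varphi$ is good for }\ell .
\end{equation}
Good functions form a vector space. Using $[tx]=t^j[x]$ and $2\kappa=n+2+2j$, one checks that goodness is preserved by the dilations $\varphi(x)\mapsto\varphi(x/t)$, and by replacing $Q$ with $tQ$, for $t\in\Q_{>0}$. In particular $\BB$ does not change when $Q$ is rescaled.

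\section{Homologically trivial divisors.}\label{converse}

\subsection{A Fourier--Jacobi coefficient.}

Let $L=U(N)\oplus U(N)\oplus W$ with $W$ even and positive definite of rank $n-2\ge1$. Write the elements of $L'$ as $x=(a,b,c,d,\lambda)\in\ZZ^4\oplus W'$, with
$$Q(x)=(ad-bc)/N+Q(\lambda).$$
Two copies of $SL_2(\ZZ)$ act on the matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, on the left and on the right. Let $\zeta$ be the isometry $(a,b,c,d,\lambda)\mapsto(a,a+b,c,c+d,\lambda)$.

\begin{prop}\label{FJ}
Suppose that $D=\sum\alpha(m,\mu)Z(m,\mu)$ is homologically trivial, where $\alpha(m,-\mu)=(-1)^j\alpha(m,\mu)$ and $\alpha(m,\mu)=0$ unless $m\equiv Q(\mu)\bmod1$. Then the projection of $\alpha$ to the eigenspace $\zeta=e(1/N)$ is the principal part of a form in $M^!_{2-\kappa}(\bar\rho_L)$. For $N=1$ this projection is $\alpha$ itself.
\end{prop}

\begin{proof}
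Write $\alpha(x)=\alpha(Q(x),x)$. We use coordinates $Z=(\tau,\sigma,z)$ on $\DD$ in which
$$(x,w)=\tfrac1N\big(a(\tau\sigma-NQ(z))+b\tau+c\sigma+d\big)+(\lambda,z).$$

\emph{Step 1: a multivalued function.} The Gysin sequence is a sequence of mixed Hodge structures \cite{Sa}, and $D$ has type $(1,1)$. By strictness, $D$ is the residue of a class in $F^1H^1(S\setminus|D|,V_j)$. Represent it by a closed smooth form with logarithmic poles whose $(0,1)$-part has values in $F^1V_j$, and average it over $\Gamma_L$. Let $I$ be a multivalued primitive and put $\Phi=(I,w^j)$.

Since $w^j\in F^jV_j$ is orthogonal to $F^1V_j$, the function $\Phi$ is holomorphic off $|D|$. Its branches and its $\Gamma_L$-translates, in weight $-j$, differ by polynomials $(v,w^j)$ with $v\in V_j\otimes\C$. These have degree at most $2j$, and degree at most $j$ in $\sigma$. Locally,
$$\Phi-\sum\alpha(x)(x,w)^j\log(x,w)$$
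is single valued and of logarithmic growth, so it is holomorphic.

Hence $\Psi=\partial_\sigma^{j+1}\Phi$ is meromorphic and periodic. It has poles only where $(a,c)\ne(0,0)$ and $\alpha(x)\neq0$. As $Q(x)$ is bounded for these $x$, there are no poles for $\im\sigma$ large, locally uniformly in $(\tau,z)$. So the coefficient $\psi(\tau,z)$ of $e(\sigma/N)$ in $\Psi$ is holomorphic. It transforms as a Jacobi form of weight $-j$ and index $W$ for $\Gamma(N)$. Let $h=(h_\lambda)$ be its theta decomposition, which has weight $2-\kappa$.

\emph{Step 2: the principal part of $h$.} Let $Y=\im Z$, and restrict to the region where $\im\tau\im\sigma-NQ(\im z)$ is large. There only hyperplanes with $a=0$ occur. For $\nu=(b,c,\lambda)\neq0$ put $\nu(Z)=(b\tau+c\sigma)/N+(\lambda,z)$. The hyperplanes lie over a locally finite set of walls $\nu(Y)=0$.

Let $\partial$ be a constant coefficient operator killing the polynomials above. The coefficient of $e(\nu(Z))$ in $\partial\Phi$ is the symbol of $\partial$ at $2\pi i\nu$ times a number $B_\nu(Y)$ independent of $\partial$. Near the wall of $\nu_0$, the polar part of $\partial\Phi$ is a function of $\nu_0(Z)$ alone. So $B_\nu(Y)$ depends only on the sign of $\nu(Y)$.

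If $\nu(Y)<0$ then $B_\nu(Y)=0$, by Koecher's argument. Indeed, choose a rational isotropic vector $e'$ on the boundary of the cone with $\nu(e')<0$. The unipotent isometries $\gamma$ of $U(N)\oplus W$ which fix $e'$ and lie in $\Gamma_L$ make $(\gamma\nu)(Y)$ tend to $-\infty$, and for these $B_{\gamma\nu}(Y)=B_\nu(Y)$. Convergence of the Fourier series of $\partial_{e'}^{2j+1}\Phi$ forces this number to vanish.

Now let $\nu=(b,1,\lambda)$ with $m=Q(\lambda)-b/N>0$. The coefficient of $e(\nu(Z))$ in $\Psi$ for $\im\sigma$ large is then equal to its jump across the wall. The vectors $\pm(0,b,1,d,\lambda)$ contribute the polar part
$$2\,j!\,N^{-j-1}\sum_{d\bmod N}\alpha(0,b,1,d,\lambda)\,\pi\cot\pi\big(\nu(Z)+d/N\big).$$
The vectors $(0,tb,t,d,t\lambda)$ with $|t|>1$ affect only multiples of $t\nu$. So after dividing $h$ by a non-zero constant depending only on $N$ and $j$, the coefficient of $q^{-m}$ in $h_\lambda$ is
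\begin{equation}\label{pp}
\sum_{d\bmod N}\alpha(0,b,1,d,\lambda)\,e(d/N).
\end{equation}

\emph{Step 3: the vector valued form.} Let $p=(a,c)^t$ and $p'=(b,d)^t$. For a function $\alpha$ on $L'/L$ and $g=(\xi\,|\,p)\in M_2(\ZZ/N)$ put
$$\tilde\alpha(g,\lambda)=\sum_{p'\bmod N}\alpha(p,p',\lambda)\,e\big(\det(\xi\,|\,p')/N\big).$$
This partial Fourier transform is invertible. It turns $\zeta$ into multiplication by $e(\det g/N)$, and it commutes with the left action of $SL_2(\ZZ)$. Checking on the two standard generators, $f$ transforms under $\bar\rho_L$ if and only if $\tilde f(g)|\gamma=\tilde f(g\gamma^{-t})$ for all $\gamma$, where the slash operator includes $\bar\rho_W$.

By \eqref{pp}, $h$ has principal part $\tilde\alpha(1)$. For $\gamma\in SL_2(\ZZ)$, the function $\Phi|\gamma$ belongs to the divisor $\gamma^tD$. So $h|\gamma$ has principal part $\tilde\alpha(\gamma^{-t})$. Define $\tilde f(g)=h|g^{-t}$ if $\det g=1$, and $\tilde f(g)=0$ otherwise. This is the required form.
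\end{proof}

\subsection{Arbitrary level.}

Suppose that $n\ge3$ and $V$ contains an isotropic plane. After rescaling $Q$, we can choose a lattice $L_0=U^2\oplus W_0$ in $V$ such that $W_0$ contains a vector with $Q=1$. Identify $L_0(N)$ with $NL_0$, carrying the form $Q/N$, so that its dual is $L_0'$.

Let $\Div(N)$ be the span of the $Z(m,\mu)$ for $L_0(N)$. By M\"obius inversion, it consists of the special divisors whose multiplicity along a primitive $x\in L_0'$ depends only on $Q(x)$ and on $x\bmod NL_0$. Every special divisor lies in some $\Div(N)$.

The group $E$ acts on $L_0'/NL_0$ through a finite group $E_N$. Since $E(e,u)$ is additive in $u$, the group $E_N$ is the product of its images on the $p$-primary parts, for $p\mid N$. Let $J_p\subset E_N$ be the normal closure of $\zeta^{N/p}$.

\begin{lem}\label{orbit}
A $J_p$-invariant element of $\Div(N)$ lies in $\Div(N/p)$.
\end{lem}

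\begin{proof}
Put $M=N/p$ and let $e_a,e_b,e_c,e_d$ be the basis of $U^2$, so that $\zeta=E(e_d,e_b)$. The Eichler transformations of $\ZZ e_b+\ZZ e_c+W_0$ carry $e_b$ to each $e_b+\lambda+Q(\lambda)e_c$. They also carry it to $\pm e_c$, because $W_0$ represents $1$. These vectors span that lattice, and $E$ is transitive on primitive isotropic $e\in U^2$. So $J_p$ contains $E(e,Mu)$ for all such $e$ and all $u\in L_0\cap e^\perp$.

Let $x,x'\in L_0'$ be primitive of the same norm, with $x'=x+My$ and $y\in L_0$. It is enough to move $x$ to $x'$ modulo $NL_0$ by $J_p$. If $p\nmid M$, then $J_p$ is the whole $p$-part of $E_N$, and Eichler's criterion applies.

If $p\mid M$, then $(x,y)\equiv0\bmod p$, so we may change $y$ modulo $p$ to make $(x,y)=0$. By Eichler's criterion we may assume $x=(0,b,1,0,\lambda)$. Both $e=-e_b$ and $e=e_d-e_b$ satisfy $(x,e)=1$, and
$$E(e,Mu)x\equiv x+M\big(u-(x,u)e\big)\bmod NL_0.$$
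These displacements add modulo $NL_0$. For the two choices of $e$, the vectors $u-(x,u)e$ with $u\perp e$ span $L_0\cap x^\perp$.
\end{proof}

\begin{prop}\label{conv}
A homologically trivial element of $\Div(N)$ is a sum of divisors $Z(f)$, with $f$ a form for $L_0(M)$ and $M\mid N$. In particular it lies in $\BB$.
\end{prop}

\begin{proof}
We use induction on $N$. The case $N=1$ is Proposition \ref{FJ}. Let $\mathcal K$ be the space of homologically trivial elements of $\Div(N)$, modulo those which are such sums. It is a representation of $E_N$ defined over $\Q$. By Proposition \ref{FJ}, $e(1/N)$ is not an eigenvalue of $\zeta$ on $\mathcal K$. Hence no primitive $N$-th root of unity is an eigenvalue.

An irreducible constituent of $\mathcal K\otimes\C$ is a tensor product over the primes dividing $N$. If every $\zeta^{N/p}$ acted non-trivially on it, $\zeta$ would have an eigenvalue of order $N$. So some $J_p$ acts trivially on it. But $\mathcal K^{J_p}=0$, by Lemma \ref{orbit} and induction. Therefore $\mathcal K=0$.
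\end{proof}

\section{Motivic cycles on surfaces of bidegree $(2,3)$.}\label{family}

In this section the weight is called $k$.

\subsection{The family.}

Let $B\subset\CP^{29}$ parametrize the smooth surfaces of bidegree $(2,3)$ in $\CP^1\times\CP^2$ all of whose fibres over $\CP^1$ are integral. Let $\YY\to B$ be the universal surface, and $\YY^k$ its $k$-th fibre power. The two hyperplane classes satisfy $F^2=0$, $F\cdot H=3$ and $H^2=2$.

Their orthogonal complement $T$ has signature $(18,2)$, and $T'/T=\ZZ/9$ with $Q(\mu)=8\mu^2/9$. By \cite[\S1.13]{Ni}, $T$ is determined by these invariants and splits off $U^2$. Projection to $T'$ identifies the classes $\beta$ with
$$\beta^2=-2,\qquad\beta\cdot F=1,\qquad\beta\cdot H=d$$
with the vectors $x$ in the cosets $1,4,7$ having $Q(x)=(3d+8)/9$. For $d\ge-2$ let $Z_d$ be the sum of $[x]$ over these vectors.

By Eichler's criterion, the primitive $x$ in $Z_d$ form one orbit. Each of the others is a multiple of a primitive vector of some $Z_{d'}$ with $d'<d$. The classes with $\beta^2=-2$ and $\beta\cdot F=0$ project to the vectors of norm $1$, which lie in the cosets $0,\pm3$. Let $\DD^\circ$ be the complement of the $\DD_x$ with $x\in T'$ and $Q(x)\in\{1,\frac29,\frac59\}$.

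\begin{lem}\label{periods}
The marked surfaces of $B$ form a principal $PGL_2\times PGL_3$-bundle over $\DD^\circ$. On such a surface, every algebraic class with $\beta^2=-2$ and $\beta\cdot F=1$ is the class of a section.
\end{lem}

\begin{proof}
If all fibres are integral, such a class is effective, so it is $P+aF$ with $P$ a section. Then $\beta^2=-2$ gives $a=0$. Also no $(-2)$-class is orthogonal to $F$. So periods of $B$ lie in $\DD^\circ$.

Conversely, take a $K3$ surface $Y$ with period in $\DD^\circ$. Changing the marking by reflections and a sign, we make $F$ nef. It then defines a genus one fibration with integral fibres, on which $H$ is relatively very ample. The direct image of $\mathcal O(H)$ has rank $3$ and degree $0$. It is trivial unless $H-F$ is effective.

Suppose $H-F=C+aF$ with $C$ effective and horizontal and $a\ge0$. Then $C\cdot F=3$ and $C^2=-4-6a$. Since integral curves have square at least $-2$, there are two possibilities. Either $a=0$ and a section $P$ is a reduced connected component of $C$, or $a=1$ and $C=2P+P'$ with disjoint sections. Then $P\cdot H=-1$ or $-2$, which is excluded on $\DD^\circ$.

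So $Y$ embeds in $\CP^1\times\CP^2$ as a member of $B$. The bundle statement now follows from the Torelli theorem and surjectivity of the period map \cite{Hu}.
\end{proof}

Let $\EE$ be the span of the $Z_d$, $Z(1,0)$ and $Z(1,3)$. Note that $Z(1,0)=0$ if $k$ is odd. Let $\EE_0\subset\EE$ consist of the residues of classes whose pullback to $B$ is $\omega(\Xi)$, for a cycle $\Xi$ on the generic fibre of $\YY^k$.

\subsection{A projector.}

Write points of $\YY^k$ as $(y_1,\dots,y_k)$ with $y_i=(t_i,z_i)\in\CP^1\times\CP^2$. Let $F_i,H_i$ be the classes pulled back from the $i$-th factor.

\begin{lem}\label{projector}
For $k\ge2$ there is a relative correspondence $\Pi$ of $\YY^k$ over $B$ which acts on the cohomology of the fibres as the projector onto $V_k$. Over any open subset of $B$, it kills the following Chow classes:
\begin{enumerate}[(a)]
\item polynomials of degree $k+1$ in the $F_i$ and $H_i$;
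\item classes supported on a divisor $t_i=t_{i'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $B$ lies in the complement of a hypersurface, $CH^i(B)=0$ for $i>0$. So subtracting from the diagonal the projectors defined by $1,F,H,FH$ leaves a relative projector $\mathsf t$. It kills these four classes and cuts out $T_\Q$. Let $\delta\in CH^2(\YY^2)$ be its class.

Multiplication by $\delta$ and contraction with $\delta$ act on the symmetric powers of the motive $(\YY,\mathsf t)$. They satisfy the usual $\mathfrak{sl}_2$ relations, since these use only that $\mathsf t$ has trace $20$. The usual formula for the traceless part of a symmetric tensor therefore defines a correspondence $\Pi$. It factors through $\mathsf t^{\otimes k}$ and the symmetriser, and it kills $\delta\times\gamma$ for every $\gamma\in CH(\YY^{k-2})$.

A monomial of degree $k+1<2k$ has degree at most $1$ in some factor, so $\mathsf t^{\otimes k}$ kills it. This proves (a).

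For (b) we may take the divisor $t_1=t_2$ and a class which is symmetric in $y_1,y_2$. This divisor is $\mathcal C\times_R\mathcal C$, where $\mathcal C$ is a family of integral plane cubics over $R=\CP^1\times\YY^{k-2}$. Let $I$ be the span of the classes $H_1^a\,pr_2^*\gamma$ and $H_2^a\,pr_1^*\gamma$, with $a\in\{0,1\}$ and $\gamma\in CH(\mathcal C)$. The divisor has class $F_1+F_2$, so the image of $I$ in $CH(\YY^k)$ is killed by $\mathsf t^{\otimes k}$.

We claim that a symmetric class is, modulo $I$, the product of the diagonal of $\mathcal C$ with a class on $R$, and that a class supported over the locus of singular cubics lies in $I$. By Noetherian induction on $R$, it is enough to check this for a cubic $C$ over a field of characteristic $0$.

If $C$ is singular, it is geometrically rational, and $CH(C\times C)$ is spanned by $1,H_1,H_2,H_1H_2$. If $C$ is smooth, symmetric divisors modulo pullbacks are the endomorphisms of the Jacobian fixed by the Rosati involution. These are the multiples of the diagonal. Symmetric zero-cycles lie in $I$, because $\mathrm{Sym}^2C$ is a $\CP^1$-bundle over $\mathrm{Pic}^2C$, so that they are detected by their degree and their sum. This proves the claim.

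Finally, a class on $R$ has the form $\gamma_0+F\gamma_1$ with $\gamma_0,\gamma_1\in CH(\YY^{k-2})$. The class $F$ is proportional to that of the discriminant divisor in $\CP^1\times B$. So $F\gamma_1$ is supported on the locus of singular cubics and contributes an element of $I$. The term $\gamma_0$ gives $\Delta_{\YY}\times\gamma_0$, which $\Pi$ kills.
\end{proof}

\subsection{The construction of cycles.}

\begin{prop}\label{relation}
Let $2\le k\le3d+3$. Modulo $\EE_0$, the divisor $Z_d$ is a combination of $Z(1,0)$, $Z(1,3)$ and the $Z_{d'}$ with $d'<d$.
\end{prop}

\begin{proof}
Let $B_d\subset B$ be the open set of surfaces with no section of degree less than $d$. Let $\mathcal U\subset\YY^k_{B_d}$ be the open set where the $t_i$ are distinct. Let $\CP=\CP^{3d+2}$ be the space of non-zero triples $s$ of binary forms of degree $d$, up to scalars.

On $\CP\times\mathcal U$, the conditions that $s(t_i)$ lie on the line $z_i\subset\C^3$ define a section of a bundle $\mathcal T$ of rank $2k$. Let $\mathcal F$ be the equation of the surface. On the zero scheme of this section, the form $\mathcal F(t,s(t))$ of degree $3d+2$ vanishes at $t_1,\dots,t_k$. It is therefore a section of the bundle $\mathcal G$ of such forms, twisted by $\mathcal O_\CP(3)\otimes\mathcal O_B(1)$. Because $k\le3d+3$, the bundle $\mathcal G$ is defined on all of $\CP\times\mathcal U$ and has rank $3d+3-k$.

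Let $\mathcal Z$ be the common zero scheme. At a point of $\mathcal Z$ the three forms have no common factor, since otherwise the surface would have a section of smaller degree. So a point of $\mathcal Z$ is a surface with a section $P$ of degree $d$ and $k$ points on $P$.

By Lemma \ref{periods}, the surfaces which occur form the divisor $Z\subset B_d$ given by the primitive vectors of $Z_d$. Sections are rigid. So $\mathcal Z$ is non-empty of dimension $\dim B-1+k$, which is the expected dimension. By \cite[Proposition 14.1]{Fu}, applied twice,
$$[\mathcal Z]=c_{top}(\mathcal T)\,c_{top}(\mathcal G)\quad\text{in }CH(\CP\times\mathcal U).$$

The right side is a polynomial in the $F_i$, the $H_i$ and the hyperplane class of $\CP$. Push forward to $\mathcal U$, and let $\mathcal P$ be the closure of the image of the cycle $[\mathcal Z]$ in $\YY^k_{B_d}$. Then $\mathcal P$ is a polynomial of degree $k+1$ in the $F_i,H_i$, plus classes supported on the divisors $t_i=t_{i'}$. Lemma \ref{projector} gives
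$$\Pi\mathcal P=0\quad\text{in }CH^{k+1}(\YY^k_{B_d}).$$

The cycle $\mathcal P$ lies over $Z$, and its general fibre is a positive multiple of $P^k$. By localization, $\Pi\mathcal P$ is the boundary of a cycle $\Xi$ defined over $B_d\setminus Z$. The residue of $\omega(\Xi)$ along $Z$ is a non-zero multiple of $x^{[k]}$.

The group $PGL_2\times PGL_3$ is connected and has no rational $H^1$. So by Lemma \ref{periods}, $\omega(\Xi)$ descends to a $\Gamma_T$-equivariant class on the complement in $\DD^\circ$ of the hyperplanes of the $Z_{d'}$ with $d'\le d$. Its residue lies in $\EE_0$. It is a combination of these $Z_{d'}$ and of $Z(1,0)$ and $Z(1,3)$, in which $Z_d$ has non-zero coefficient.
\end{proof}

\subsection{Counting the relations.}

The group $\Gamma^1(3)$ is generated by $\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. Let $\mathfrak u\in\C[\ZZ/9]$ be the characteristic function of $\{1,4,7\}$. The first generator multiplies $\mathfrak u$ by $e(2/3)$. The second fixes it, because the Fourier transform of $\mathfrak u$ is supported on the isotropic subgroup $\{0,3,6\}$. Call the resulting character $\chi$.

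\begin{thm}\label{count}
Let $k\ge5$ and let $\ell$ be a linear functional on $\EE/\EE_0$. Then
$$\sum_{d\ge-2}\ell(Z_d)\,q^{(3d+8)/9}\in S_{10+k}(\Gamma^1(3),\chi).$$
\end{thm}

\begin{proof}
Let $\epsilon=1$ for $k$ even and $\epsilon=0$ for $k$ odd. By Proposition \ref{relation}, $\EE/\EE_0$ is spanned by $Z(1,0)$, $Z(1,3)$ and the $Z_d$ with $-2\le d\le\lceil k/3\rceil-2$. So
\begin{equation}\label{upper}
\dim\EE/\EE_0\le\lceil k/3\rceil+2+\epsilon .
\end{equation}

By Proposition \ref{FJ} with $N=1$, the coefficients of any $g\in S_{10+k}(\rho_T)$ define a functional on $\EE/\EE_0$. We produce enough such forms. The function $\eta(\tau/3)^7\eta(\tau)^3$ is a cusp form of weight $5$ and character $\chi$, as one sees from its expansions at the two cusps. The ring of modular forms on $\Gamma^1(3)$ is free on generators of weights $1$ and $3$. Hence
$$\dim S_{10+k}(\Gamma^1(3),\chi)\ge\lfloor(k+5)/3\rfloor+1=\lceil k/3\rceil+2.$$

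For $G$ in this space, let $g$ be the sum of the translates of $G\mathfrak u$ over $\Gamma^1(3)\backslash SL_2(\ZZ)$. The cosets are represented by $\pm\left(\begin{smallmatrix}1&i\\0&1\end{smallmatrix}\right)$ for $i=0,1,2$, and by $\pm\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Only the three with upper left entry $1$ contribute to the components $1,4,7$, and they give $g_1+g_4+g_7=3G$.

If $k$ is even, take also a level one cusp form of weight $10+k$ with non-zero first coefficient, placed in the components $0,3,6$. Its functional kills every $Z_d$ but not $Z(1,0)$.

These functionals are independent, and by \eqref{upper} they span the dual of $\EE/\EE_0$. Each has the stated property.
\end{proof}

\section{The general case.}\label{general}

Let $\II$ be the even unimodular lattice of signature $(18,2)$. We return to weight $j$ on $V$.

\begin{prop}\label{restrict}
Let $L\subset V$ be an even lattice with a primitive embedding in $\II$. Suppose that its complement $K$ has rank at least $3$ and contains a vector $v$ with $Q(v)\equiv2\bmod3$. If $\ell$ kills all motivic divisors, then $(\Theta_\ell(\mu))_{\mu\in L'/L}$ lies in $S_\kappa(\rho_L)$.
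\end{prop}

\begin{proof}
\emph{Step 1: removing short vectors.} For a large prime $p$, choose $u\in K$ with $p\nmid Q(u)$, and with $p\nmid(u,y)$ for every non-zero $y\in K$ with $Q(y)\le9$. Choose $u'\in L$ with $Q(u')\equiv-Q(u)\bmod p^2$. The sublattices of $K$ and $L$ defined by $p\mid(\cdot,u)$ and $p\mid(\cdot,u')$ have opposite discriminant forms. So they are again complementary in a copy of $\II$, and the first contains $pv$. It suffices to treat a sublattice of $L$, so we may assume that $Q(y)>9$ for all non-zero $y\in K$.

The lattice $\{x\in\II:3\mid(x,v)\}$ has the signature and discriminant form of $T$. We identify it with $T$, changing the sign of $v$ if necessary so that $v/3+\II$ is the union of the cosets $1,4,7$. Then $L\subset T$. The period domain $\DD_L$ of $L$ meets $\DD^\circ$, since $3x\in\II$ for all $x\in T'$. So, over a finite cover $S'$ of an open subset of $S$, there is a model induced by a map $S'\to B$. Its fibres carry the classes of $K$ as divisor classes.

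\emph{Step 2: restriction of cycles.} Let $R$ be a harmonic polynomial on $K_\Q$ of degree $r\ge4$, and put $k=j+r$. Write $x=x_L+x_K$. Contracting with $R$ and projecting gives a map $\phi_R:V_k(T_\Q)\to V_j$ with
$$\phi_R(x^{[k]})=R(x_K)\,x_L^{[j]}.$$
On the model over $S'$ it is induced by a correspondence, namely intersection with divisors on $r$ of the factors, followed by a projector.

Let $\sum\alpha(x)[x]\in\EE_0$ be the residue of $\omega$, which comes from a cycle $\Xi$. The class $\phi_R\omega$ has no residue along the hyperplanes containing $\DD_L$, since $x_L=0$ for these. It therefore restricts to $\DD_L$, where its residue is
\begin{equation}\label{res}
\sum_{Q(x_L)>0}\alpha(x)R(x_K)[x_L].
\end{equation}

This divisor is motivic. To see this, deform the equations $\mathcal F_s$, $s\in S'$, to $\mathcal F_s+\varepsilon\mathcal F_0$ with $\mathcal F_0$ general. The pullback of $\Xi$ is defined at the generic point of this deformation. Specialize it to $\varepsilon=0$ by multiplying by $\varepsilon\in CH^1(\cdot,1)$ and taking the boundary. Both operations commute with Betti realization, and for a class which extends over $\varepsilon=0$ the result is its restriction, up to sign. So $\phi_R$ carries the specialized cycle to one whose class is $\pm\phi_R\omega|_{S'}$.

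Thus applying $\ell$ to \eqref{res} defines a functional on $\EE/\EE_0$. Write $\mu\mapsto\mu'$ for the gluing map $L'/L\to K'/K$, and put
$$\theta_{\mu,R}(\tau)=\sum_{y\in K+\mu'+v/3}R(y)q^{Q(y)}.$$
Theorem \ref{count} gives
\begin{equation}\label{contract}
\sum_\mu\theta_{\mu,R}\,\Theta_\ell(\mu)\in S_{10+k}(\Gamma^1(3),\chi).
\end{equation}
By linearity this holds for complex $R$ as well.

\emph{Step 3: independence of the theta series.} We claim that for every $\tau$, the vectors $(\theta_{\mu,R}(\tau))_\mu$ with $\deg R\ge4$ span $\C[L'/L]$. Suppose that $(a_\mu)$ annihilates them, and put
$$\vartheta(z)=\sum_\mu a_\mu\sum_{y\in K+\mu'+v/3}e\big(Q(y)\tau+(y,z)\big),\qquad z\in K_\C.$$
If $z$ is isotropic, the powers of $(y,z)$ are harmonic in $y$. So $\vartheta(tz)$ is a polynomial in $t$.

The function $|\vartheta(z)|\exp(-2\pi Q(\im z)/\im\tau)$ is continuous on the torus $K_\C/(K+\tau K)$. The isotropic cone is irreducible and spans $K_\C$. So for a very general isotropic $z$, every ray $\{tz:t>t_0\}$ is dense in this torus. The function tends to $0$ along such a ray, so it vanishes identically. Hence all $a_\mu=0$, which proves the claim.

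\emph{Step 4: modularity.} By Step 3 and Cramer's rule, \eqref{contract} shows that each $\Theta_\ell(\mu)$ is holomorphic on the upper half plane.

The lattice $\{y\in K:3\mid(y,v)\}$ has discriminant form $K'/K\oplus\ZZ/9$, and $\theta_{\mu,R}$ is obtained from its theta series by pairing with $\mathfrak u$. So $(\theta_{\mu,R})_\mu$ transforms under $\Gamma^1(3)$ with weight $10+k-\kappa$ and representation $\chi\bar\rho_L$. By \eqref{contract} and Step 3, $(\Theta_\ell(\mu))_\mu$ transforms under $\Gamma^1(3)$ with weight $\kappa$ and representation $\rho_L$.

Its exponents show that it also transforms correctly under $\tau\mapsto\tau+1$. This translation and $\Gamma^1(3)$ generate $SL_2(\ZZ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (i) $\Rightarrow$ (ii) is the Gysin sequence, and (ii) $\Rightarrow$ (iii) is Proposition \ref{conv}. For (iii) $\Rightarrow$ (i), let $\ell$ kill all motivic divisors. By \eqref{good} and Lemma \ref{models}, it is enough to show that every $\varphi$ is good for $\ell$.

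Let $L_1$ be a maximal even lattice in $V$. After a dilation, $\varphi$ is supported on $L_1$, so it is a combination of characters of $L_1$ of finite order. Let $L$ be the kernel of one such character. It suffices to show that the cosets in $L'/L$ are good.

The discriminant form of $L_1$ is anisotropic, so its $p$-part has at most $2$ generators for odd $p$ and at most $3$ for $p=2$. The groups $L_1/L$ and $L'/L_1'$ are cyclic. So $L'/L$ has at most $5$ generators, and its $3$-part has at most $4$.

An even lattice of signature $(n,2)$ embeds primitively in $\II$ if $18-n$ exceeds the number of generators of its discriminant group \cite[Corollary 1.12.3]{Ni}. Since $18-n\ge6$, this applies to $L$. The complement $K$ has a unimodular summand of rank at least $2$ over $\ZZ_3$, so it represents $2$ modulo $3$. Now Proposition \ref{restrict} applies.
\end{proof}

\section{An example: level two.}\label{leveltwo}

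We prove Theorem \ref{two}. For the Siegel threefold $L_0=U^2\oplus\langle2\rangle$, and $H_\Delta$ is given by the primitive $x\in L_0'$ with $Q(x)=\Delta/4$. The group $\Gamma(2)$ acts trivially on $L_0'/2L_0$ and contains the conjugates of the transvection $\zeta^2$. So by Lemma \ref{orbit}, the special divisors of level $2$ are the elements of $\Div(2)$. We have $L=L_0(2)$ and $j=1$. The residue of any cycle is special, because a non-zero residue is a primitive divisor class on the fibres.

\subsection{The obstructions.}

Write $L'/L=(\ZZ/2)^4\oplus\ZZ/4$. If $\Delta$ is even then $\mu=-\mu$, so $Z(\Delta/8,\mu)=0$. For the same reason $\Div(1)=0$. The divisors $Z(m,(\nu,1))$, with $\nu\in(\ZZ/2)^4$ and $m\equiv Q(\nu)+\frac18\bmod1$, each contain a primitive vector and form a basis of $\Div(2)$.

By Theorem \ref{main} and Proposition \ref{conv}, the residues are exactly the $Z(f)$ with $f\in M^!_{-3/2}(\bar\rho_L)$ having rational principal part. Such an $f$ is determined by $Z(f)$, since its weight is negative. By duality, the quotient of $\Div(2)$ by the residues is dual to $S_{7/2}(\rho_L)$.

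A form $g$ in this space is odd in $\mu$, so its only components are $g_{(\nu,\pm1)}=\pm\eta^3h_\nu$. Here $h$ is a holomorphic form of weight $2$ for the Weil representation of $U(2)^2$. By Step 3 of Proposition \ref{FJ}, this is the permutation representation of $SL_2(\ZZ/2)$ on $M_2(\ZZ/2)$. It has one fixed point, three orbits of size $3$ and one free orbit. So
$$\dim S_{7/2}(\rho_L)=3\dim M_2(\Gamma_0(2))+\dim M_2(\Gamma(2))=5.$$

Let $\theta=\sum q^{r^2/2}$. The space $M_2(\Gamma(2))$ is spanned by the parts of $\theta^4$ with integral and with half-integral exponents. Each $h_\nu$ is a multiple of one of them, according to $Q(\nu)$. As $M_2(\Gamma(2))$ is an irreducible representation, a non-zero $h$ has non-zero components of both kinds.

In particular $h$ is determined by its constant terms. So the ten components of $H_1$ span the five dimensional quotient. Since the locus of Jacobians is the complement of $H_1$, this gives (b), after subtracting the decomposable part of the cycle.

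If $\Delta$ is odd and squarefree, a component of $H_\Delta$ is $Z(\Delta/8,(\nu,1))$ for some $\nu$. Its pairing with $g$ is $c(\Delta)$ times the multiple occurring in $h_\nu$. The group $Sp_4(\ZZ)$ permutes these components transitively. So one of them is a residue if and only if $c(\Delta)=0$. This gives (c), once we know that the residue map is injective.

\subsection{Injectivity.}

The locus of Jacobians is $M_{0,6}$. Over it, the Kummer surface $\mathcal X$ is the resolution of the double plane $z^2=f(x_1)f(x_2)$ over $\mathrm{Sym}^2\CP^1$, where $f$ is the binary sextic. The transcendental motives of $A_\eta$ and $\mathcal X_\eta$ agree \cite{KMP}. The other summands of their motives come from points and curves, and carry only decomposable cycles. So
$$H^3_{\M}(A_\eta,\Q(2))_{ind}=\mathsf t\,CH^2(\mathcal X_\eta,1),$$
where $\mathsf t$ is the transcendental projector. As in Lemma \ref{projector}, $\mathsf t$ is defined over all of $M_{0,6}$. The covering involution $\iota$ acts by $-1$ on its image, since the quotient surface is rational.

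Let $\mathcal N$ be the subspace of cycles with no residue on $M_{0,6}$. Their boundaries along divisors of $M_{0,6}$ vanish, so they extend outside a subset of codimension $2$. The remaining obstruction is a combination of full fibres over that subset, which $\mathsf t$ kills. So they extend to $\mathcal X$.

Let $\mathcal X^\circ$ be the complement of the inverse images of the six branch lines and of the conic $x_1=x_2$. Ordering $x_1,x_2$ and moving them to $0,\infty$ gives a finite cover of $\mathcal X^\circ$. This cover is the complement of the hypersurfaces $b_i=b_{i'}$ in the torus
$$\{z^2=b_1\cdots b_6,\ b_6=1\}.$$
A torus has $CH^2(\cdot,1)=0$, and the components of these hypersurfaces are translates of tori, so have trivial Picard group. By localization, $CH^2(\mathcal X^\circ,1)=0$.

Hence an element of $\mathcal N$ is a sum $\sum(C_i,f_i)$ over the removed curves, and each $f_i$ has zeros and poles only where these curves meet. Apply $1-\iota$. The six ramification curves are fixed pointwise and drop out. On each of the fifteen exceptional curves $\iota^*f_i=\pm f_i$, so these drop out too.

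What remains is $(C,u)-(C',u)$, where $C$ and $C'$ are the two curves over the conic and $u$ is a unit on the conic minus its six points of tangency. If $u$ comes from the base, this cycle is decomposable. Therefore $\dim\mathcal N\le5$.

On the other hand, $\mathcal N$ maps onto the space of residues supported on $H_1$, which has dimension $10-5=5$. So the residue map is injective on $\mathcal N$. As $\mathcal N$ contains its kernel, it is injective. This completes the proof of Theorem \ref{two}. \qed

\section{Complements.}

One would expect Theorem \ref{main} to hold for all families of $K3$ surfaces, and we have not proved this. Proposition \ref{restrict} reaches some lattices with $13\le n\le15$. But the construction needs a genus one fibration, so it says nothing about $K3$ surfaces of Picard number one.

For $j\ge2$ we determine the boundary only up to homological equivalence in the fibres, whereas for $j=1$ we determine it exactly. We have proved that the residue map is injective only in the case of Theorem \ref{two}. Finally, the conjectures of \cite{Sr1} also identify the regulator of the cycle attached to $f$ with a Borcherds lift of $f$. We have not computed regulators here.

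\end{document}
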